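\documentclass[reqno,11pt]{amsart}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}{Condition}
\renewcommand{\thecondition}{A\arabic{condition}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\ee}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Poisson statistics for zeros of coefficients]
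{Poisson statistics for the zeros of coefficients of random matrix products and for random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(g_n)_{n\geq1}$ be independent and identically distributed holomorphic maps from a domain $U\subset\C$ to a complex semisimple group, which acts on a space $V$ by a fundamental representation. Put $G_n=g_n\cdots g_1$ and consider the zeros of $z\mapsto\langle f,G_n(z)v\rangle$. Assuming an exponential moment, Zariski density and proximality, we prove that these zeros are asymptotically Poisson near almost every point of their limiting distribution. The law of $g_1$ may be finitely supported. We deduce Poisson local eigenvalue statistics for random band matrices of any fixed width with general entries, such as random signs, in both the Hermitian and the non-Hermitian case. The same holds for the Anderson model with a complex potential on the line or on a strip. The Minami estimate is not available for these models. We replace it by an exponential separation of the zeros, which comes from the regularity of the projective random walk in higher representations.
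\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main objectives}

The eigenvalues of a localized disordered system are expected to look locally like independent points. For a Hermitian random band matrix, this is predicted whenever the width $W$ is much smaller than the square root of the size \cite{CMI90,FM91}. For non-Hermitian systems, the expected limit is a Poisson process in the complex plane, and it serves as a numerical test of localization; see for instance \cite{HS20}.

For Schr\"odinger operators the first proofs are due to Molchanov \cite{Mol81} and Minami \cite{Min96}, and a general theory was built by Germinet and Klopp \cite{GK14}. Its main input is the Minami estimate, which bounds the probability of finding two eigenvalues in a short interval. The proof of this estimate uses self-adjointness and a regular law of the entries. For real symmetric band matrices, Brodie and Hislop \cite{BH20} obtained the Poisson limit for fixed $W$ and entries with a regular density. Fan and Zou \cite{FZ26} have recently reached the predicted range of $W$, up to a logarithm, for Gaussian block band matrices.

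For singular laws the known Poisson limits concern tridiagonal self-adjoint operators and their continuous analogues. Klopp \cite{Klo14} derived a Minami type estimate on the real line from a Wegner estimate. Bourgain treated H\"older laws \cite{Bou14a} and Bernoulli potentials with certain small algebraic couplings \cite{Bou14b}. Hislop and Nakano \cite{HN25} studied random polymer models. Han \cite{Han26} has proved the Poisson limit on $\Z$ for every bounded non-constant real potential, at every energy in the interior of the spectrum. When $W\geq2$, localization is known for singular laws \cite{KLS90,MS22}. To our knowledge, the local statistics has remained open even for pentadiagonal matrices of random signs.

Less is known without self-adjointness. Goldsheid and Khoruzhenko \cite{GK05} found the limiting eigenvalue distribution of non-Hermitian Jacobi matrices. They also showed that the non-real eigenvalues of the periodic Hatano--Nelson model are regularly spaced \cite{GK03}. We know of no proof of the planar Poisson limit for a non-Hermitian Anderson model or band matrix, even for $W=1$ and Gaussian entries.

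In all these models the characteristic polynomial is, up to a constant factor, a coefficient
\begin{align}\label{Def-Pn}
P_n(z)=\langle f,G_n(z)v\rangle,\qquad G_n(z)=g_n(z)\cdots g_1(z),
\end{align}
of a product of independent and identically distributed (i.i.d.) matrices depending holomorphically on $z$. We therefore study the zeros of \eqref{Def-Pn} in general.

The first objective is a Poisson limit theorem for these zeros. Let $Z_n$ be their counting measure, let $\lambda_1(z)$ be the first Lyapunov exponent, and put $\cN=\frac1{2\pi}\Delta\lambda_1$. We show that, for $\cN$-almost every $z_0$,
\begin{align}\label{Poisson}
\E\, e^{-Z_n(\varphi_n)}-\exp\Big(-n\int(1-e^{-\varphi_n})\,d\cN\Big)\longrightarrow0
\end{align}
for test functions $\varphi_n\geq0$ supported in discs around $z_0$ of $\cN$-measure $O(1/n)$; see Theorem \ref{Thm-Poisson}. The second term in \eqref{Poisson} is the Laplace functional of the Poisson process with intensity $n\cN$.

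The second objective is a substitute for the Minami estimate which needs neither a density nor self-adjointness. For a uniformly distributed $f$ and any $\ee>0$, we prove that, outside an event of exponentially small probability, no two zeros in a given compact set are within $e^{-\ee n}$ of each other; see Theorem \ref{Thm-Sep}.

The third objective is to apply \eqref{Poisson} to band matrices of fixed width and to the Anderson model with a complex potential; see Theorem \ref{Thm-Band}.

\subsection{Proof strategy}

We start from the method used by Xiao, Grama and Liu \cite{XGL21} to prove limit theorems for a single coefficient, which goes back to Guivarc'h and Raugi \cite{GR85} and Benoist and Quint \cite{BQ16}. For $\|f\|=1$ one writes
\begin{align}\label{Decomp}
\log|\langle f,G_nv\rangle|=\log\|G_nv\|+\log\delta(f,G_nv),\qquad
\delta(f,u)=\frac{|\langle f,u\rangle|}{\|f\|\,\|u\|}.
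\end{align}
The first term is an additive cocycle. The second is controlled by a regularity estimate: $\delta(f,G_nv)$ is very unlikely to be smaller than $e^{-\ee n}$. We use this estimate in two ways.

Since $Z_n=\frac1{2\pi}\Delta\log|P_n|$, the decomposition \eqref{Decomp} suggests that $Z_n$ is additive in time, up to boundary terms. Lemma \ref{Lem-Local} makes this precise through a cross-ratio of four coefficients. This step is a probabilistic form of an idea of Goldstein and Schlag \cite{GS08}, who counted zeros of quasi-periodic determinants by combining the avalanche principle with Jensen's formula.

The main difficulty is to exclude clusters of zeros. Split the product at a time $j$, so that $P_n=\langle w_j,u_j\rangle$, where $u_j(z)=G_j(z)v$ depends on the past and the covector $w_j(z)$ on the future. We choose $j$ as the first time at which $u_j$ varies on an exponentially small scale near the given point. Only polynomially many discs arise in this way. On each of them, $u_j$ is close to a polynomial curve of bounded degree, while the direction of $w_j$ is almost constant. Two close zeros force the hyperplane $\ker w_j$ to be almost tangent to this curve, so that a polynomial of discriminant type almost vanishes at $w_j$. Such a polynomial is a coefficient of the random walk in a higher representation, and the regularity estimate applies to it.

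By the separation theorem, the close pairs of zeros of all lengths together define a finite measure. Differentiating this measure with respect to $\cN$ gives a second moment bound at almost every point. We then conclude by the usual superposition of independent blocks, as in \cite{Min96}.

\section{Main results}

\subsection{Notation and conditions}

Let $V$ be a complex vector space of finite dimension at least $2$, with a Hermitian norm. The induced norms on $V^*$, on tensor powers and on operators are also written $\|\cdot\|$. For $g\in\mathrm{GL}(V)$, let $g^*$ be the transposed map on $V^*$, and put $N(g)=\max\{\|g\|,\|g^{-1}\|\}$. The angular distance between the lines through $u$ and $u'$ is $d(u,u')=\|u\wedge u'\|/(\|u\|\|u'\|)$. We write $B(z,r)$ for a closed disc, and $\D_r=\{|z|<r\}$. Zeros and eigenvalues are counted with multiplicity. The letters $c,C$ denote positive constants which may change from line to line.

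Let $\mathbf G\subset\mathrm{SL}(V)$ be a connected semisimple complex algebraic group acting irreducibly on $V$. Let $U\subset\C$ be a domain, and let $(g_n)_{n\geq1}$ be i.i.d.\ random holomorphic maps from $U$ to $\mathbf G$.

\begin{condition}[Exponential moment]\label{A1}
For each compact $K\subset U$ there is $\eta>0$ such that $\E\sup_{z\in K}N(g_1(z))^\eta<\infty$.
\end{condition}

Let $\Gamma_z$ be the semigroup generated by the support of the law of $g_1(z)$. A semigroup is called proximal if one of its elements has a unique eigenvalue of maximal modulus and this eigenvalue is algebraically simple.

\begin{condition}[Density and proximality]\label{A2}
For each $z\in U$, the semigroup $\Gamma_z$ is proximal and is dense in $\mathbf G$ for the complex Zariski topology.
\end{condition}

\begin{condition}[Fundamental representation]\label{A3}
The highest weight of $V$ is a fundamental weight.
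\end{condition}

Condition \ref{A3} holds for $\mathrm{SL}_m(\C)$ acting on $\wedge^p\C^m$, $1\leq p<m$. It also holds for $\mathrm{Sp}_{2W}(\C)$ acting on the subspace of $\wedge^W\C^{2W}$ spanned by the Lagrangian subspaces.

The Lyapunov exponents are defined by
\[
\lambda_1(z)=\lim_{n\to\infty}\frac1n\E\log\|G_n(z)\|,\qquad
\lambda_1(z)+\lambda_2(z)=\lim_{n\to\infty}\frac1n\E\log\|\wedge^2G_n(z)\|.
\]
The function $\lambda_1$ is locally bounded. It is subharmonic, being the decreasing limit of the functions $2^{-k}\E\log\|G_{2^k}\|$. Hence $\cN=\frac1{2\pi}\Delta\lambda_1$ is a Radon measure on $U$.

\subsection{Poisson statistics for the zeros}

Fix unit vectors $v\in V$ and $f\in V^*$. Let $Z_n$ be the counting measure of the zeros of the function $P_n$ in \eqref{Def-Pn}. We put $Z_n=0$ if $P_n$ vanishes identically, an event of exponentially small probability by \eqref{Reg} below.

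\begin{theorem}\label{Thm-Poisson}
Assume \ref{A1}, \ref{A2} and \ref{A3}. Then $Z_n/n\to\cN$ vaguely in probability, and $\cN$-almost every $z_0\in U$ has the following property. Let $r_n\to0$ satisfy $\cN(B(z_0,r_n))=O(1/n)$. Let $\varphi_n\geq0$ be $C^2$ functions supported in $B(z_0,r_n)$, with $\|\varphi_n\|_{C^2}=O(n^\beta)$ for some $\beta>0$. Then \eqref{Poisson} holds.

In particular, let $\varrho$ be the density of the absolutely continuous part of $\cN$, and let $z_j$ denote the zeros of $P_n$. For Lebesgue almost every $z_0$ with $\varrho(z_0)>0$, the process $\sum_j\delta_{\sqrt n(z_j-z_0)}$ converges in distribution to the Poisson process on $\C$ with constant intensity $\varrho(z_0)$.
\end{theorem}

The convergence of $Z_n/n$ is a version of the Thouless formula; see \cite{GK05}, and Deroin and Dujardin \cite{DD12} for holomorphic families in $\mathrm{PSL}_2(\C)$. The new assertion is the local one. We state it in the form \eqref{Poisson} because $\cN$ may be singular, and then it need not have a scaling limit at $z_0$.

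The words ``almost every'' cannot be removed. Indeed, let $z_*$ lie in the support of $\cN$. The family $g_n(z_*+z^2)$ satisfies our conditions near $0$, and its zeros are symmetric about $0$. Condition \ref{A3} cannot be dropped either: in the symmetric square of $\C^2$, the coefficient given by $f\otimes f$ and $v\otimes v$ is $P_n^2$.

\subsection{Separation of the zeros}

The main step towards Theorem \ref{Thm-Poisson} is the following estimate. It has no exceptional set of parameters.

\begin{theorem}\label{Thm-Sep}
Assume \ref{A1}, \ref{A2} and \ref{A3}. Let $f_n$ be uniformly distributed on the unit sphere of $V^*$ and independent of $G_n$. For every compact $K\subset U$ and every $\ee>0$, there are $c,C>0$ such that, for all $n\geq1$,
\[
\PP\big(\langle f_n,G_n(\cdot)v\rangle\text{ has two zeros in $K$ at distance at most }e^{-\ee n}\big)\leq Ce^{-cn}.
\]
\end{theorem}

\subsection{Band matrices and the non-Hermitian Anderson model}

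Fix $W\geq1$. Let $(\sA_k,\sB_k,\sC_k)_{k\geq1}$ be i.i.d.\ triples of complex $W\times W$ matrices, and consider the matrix of size $nW$
\[
H_n=\begin{pmatrix}
\sA_1&\sB_1&&\\
\sC_1&\sA_2&\ddots&\\
&\ddots&\ddots&\sB_{n-1}\\
&&\sC_{n-1}&\sA_n
\end{pmatrix}.
\]
Let $\mathcal L$ be the complex linear span of the differences of points in the support of the law of $\sA_1$.

\begin{condition}[Band matrices]\label{A4}
The block $\sA_1$ is independent of $(\sB_1,\sC_1)$. The blocks $\sB_1,\sC_1$ are a.s.\ invertible, and $\E(\|\sA_1\|+N(\sB_1)+N(\sC_1))^\eta<\infty$ for some $\eta>0$. Moreover, one of the following holds:
\begin{itemize}
\item[(i)] $\mathcal L$ is the space of all matrices;
\item[(ii)] $\sA_1=\sA_1^T$, $\sC_1=\sB_1^T$, and $\mathcal L$ is the space of all symmetric matrices;
\item[(iii)] $\sB_1=\sC_1=I$, and $\sA_1$ is the sum of the adjacency matrix of a fixed connected graph and a diagonal matrix with i.i.d.\ non-constant complex entries.
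\end{itemize}
\end{condition}

Let $\xi$ be any non-constant real or complex random variable such that $\E(|\xi|^\eta+|\xi|^{-\eta})<\infty$ for some $\eta>0$. Case (i) contains the matrices whose entries in the band $|i-j|\leq W$ are independent copies of $\xi$. Indeed, $\sB_1$ and $\sC_1$ are then triangular, with copies of $\xi$ on the diagonal. Case (ii) contains the symmetric version of this ensemble. Case (i) also contains the Hermitian version, with a non-constant real diagonal, when $\xi$ is not carried by a line. Case (iii) is the Anderson model with a complex potential on a strip. Some restriction on $\xi$ near $0$ is needed: if $\xi$ takes the values $0$ and $1$, the matrix splits into small blocks and its eigenvalues have large multiplicities.

\begin{theorem}\label{Thm-Band}
Assume \ref{A4}, and let $Z_n=\sum_j\delta_{z_j}$ be the counting measure of the eigenvalues of $H_n$.
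\begin{itemize}
\item[(a)] The conclusions of Theorem \ref{Thm-Poisson} hold with $U=\C$ and a measure $\cN$ of total mass $W$.
\item[(b)] Suppose that the diagonal entries are i.i.d., independent of the other entries, and have a density in the Schwartz class on $\C$. Then $\cN$ has a smooth density $\varrho$. For $\cN$-almost every $z_0$, the process $\sum_j\delta_{\sqrt n(z_j-z_0)}$ converges in distribution to the Poisson process on $\C$ with intensity $\varrho(z_0)$.
\item[(c)] Suppose that $H_n$ is Hermitian, and put $F(x)=\cN((-\infty,x])$. For $\cN$-almost every $x_0\in\R$, the unfolded process $\sum_j\delta_{n(F(z_j)-F(x_0))}$ converges in distribution to the Poisson process on $\R$ with intensity $1$.
\end{itemize}
\end{theorem}

For the Anderson model on $\Z$ with a bounded real potential, Han's theorem \cite{Han26} is stronger than (c), since it covers every interior energy. Part (c) is new for singular laws and $W\geq2$, and parts (a) and (b) are new in the non-Hermitian case already for $W=1$. Our constants depend on $W$. The regime of growing width, treated for Gaussian entries in \cite{FZ26}, is not addressed here.

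\section{Uniform regularity estimates}\label{Sec-Reg}

In Sections \ref{Sec-Reg}--\ref{Sec-Poisson} we assume \ref{A1}--\ref{A3}. Theorems \ref{Thm-Poisson} and \ref{Thm-Sep} are local. After an affine change of variable, we may thus suppose that $\overline{\D_4}\subset U$ and study the zeros in $\D_1$. We put
\[
N_i=\sup_{z\in\D_4}N(g_i(z)),\qquad G_{a,b}=g_b\cdots g_{a+1}\quad(0\leq a\leq b),
\]
so that $\E N_1^\eta<\infty$ for some $\eta>0$.

\subsection{Regularity with respect to hyperplanes and hypersurfaces}

We recall two known results. The first is due to Furstenberg and to Guivarc'h and Raugi. Strong irreducibility means that no finite union of proper non-zero subspaces is invariant.

\begin{lemma}[{\cite[Chapters 4 and 10]{BQ16}}]\label{Lem-Known}
Consider products $G_n$ of i.i.d.\ invertible complex matrices with $\E\log N(g_1)<\infty$. Suppose that the semigroup generated by the support is strongly irreducible and proximal. Then $\lambda_1>\lambda_2$, and $\frac1n\E\log\|G_nv\|\to\lambda_1$ uniformly over unit vectors $v$.
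\end{lemma}

Let $X\subset V^*$ be the closure of the $\mathbf G$-orbit of a highest weight vector. It is an irreducible algebraic cone which spans $V^*$. Let $\cR=\bigoplus_{k\geq0}\cR_k$ be its ring of polynomial functions, graded by the degree. The span $V_k$ of the tensors $w^{\otimes k}$, $w\in X$, is generated by a highest weight vector, so it is an irreducible $\mathbf G$-module. The space $\cR_k$ is the dual of $V_k$, and we give it the dual norm. The highest weight of $V^*$ is fundamental by \ref{A3}. This is used only through the following theorem of Vinberg and Popov.

\begin{lemma}[\cite{VP72}]\label{Lem-UFD}
If the highest weight of $V^*$ is fundamental, then $\cR$ is a unique factorization domain.
\end{lemma}

For fixed $z$, the first two estimates below are in \cite{BQ16}, and our derivation of \eqref{Reg} follows the scheme used there and in \cite{XGL21}. Passing to a higher representation in order to avoid a subvariety is also a known device; see \cite{Aou13}. We include the proof because we need uniformity in $z$.

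\begin{proposition}\label{Prop-Reg}
There is $\theta>0$ such that, for all $\ee>0$ and $k\geq1$, there are $c,C>0$ with
\begin{align}
\PP\big(\|\wedge^2G_n(z)\|>e^{-\theta n}\|G_n(z)\|^2\big)&\leq Ce^{-cn},\label{Gap}\\
\PP\big(|\langle f,G_n(z)v\rangle|<e^{-\ee n}\|G_n(z)\|\big)&\leq Ce^{-cn},\label{Reg}\\
\PP\big(|Q(G_n(z)^*w)|<e^{-\ee n}\|G_n(z)^*w\|^k\big)&\leq Ce^{-cn},\label{RegQ}
\end{align}
for all $n\geq1$, $z\in\D_2$, and all unit vectors $v\in V$, $f\in V^*$, $w\in X$, $Q\in\cR_k$.
\end{proposition}

\begin{proof}
Since $\mathbf G$ is connected, a Zariski dense subsemigroup is strongly irreducible in every irreducible representation. Fix $z_*\in\overline{\D_2}$, write $\lambda_i=\lambda_i(z_*)$, and let $0<\ee<(\lambda_1-\lambda_2)/20$. By Lemma \ref{Lem-Known} there is $m$ such that, at $z=z_*$,
\begin{gather*}
\E\log\|G_m\|<m(\lambda_1+\ee),\qquad \E\log\|\wedge^2G_m\|<m(\lambda_1+\lambda_2+\ee),\\
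\min_{\|v\|=1}\E\log\|G_mv\|>m(\lambda_1-\ee),\qquad \min_{\|f\|=1}\E\log\|G_m^*f\|>m(\lambda_1-\ee).
\end{gather*}
By dominated convergence these inequalities persist in a neighbourhood of $z_*$. Using \ref{A1} and $e^x\leq1+x+x^2e^{|x|}$, we find a small $s>0$ such that, in this neighbourhood,
\[
\E\|G_m\|^s\leq e^{sm(\lambda_1+2\ee)},\qquad \max_{\|v\|=1}\E\|G_mv\|^{-s}\leq e^{-sm(\lambda_1-2\ee)},
\]
and similarly for $\wedge^2G_m$ and $G_m^*f$. The four left-hand sides are submultiplicative in $m$. By Markov's inequality, outside an event of probability at most $Ce^{-cn}$,
\begin{gather*}
\|G_n\|\leq e^{n(\lambda_1+3\ee)},\qquad \|\wedge^2G_n\|\leq e^{n(\lambda_1+\lambda_2+3\ee)},\\
\min\{\|G_nv\|,\|G_n^*f\|\}\geq e^{n(\lambda_1-3\ee)}.
\end{gather*}
This gives \eqref{Gap} near $z_*$, with $\theta=(\lambda_1-\lambda_2)/2$. For unit vectors $v,v',f,f'$ we have
\begin{align}\label{Binet}
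|\langle f,gv\rangle\langle f',gv'\rangle-\langle f,gv'\rangle\langle f',gv\rangle|\leq\|\wedge^2g\|.
\end{align}
Choosing $v'$ and $f'$ to maximize the second product, we get $|\langle f,gv\rangle|\,\|g\|\geq\|gv\|\|g^*f\|-\|\wedge^2g\|$. Hence, off the same event and for large $n$, we have $|\langle f,G_nv\rangle|\geq\frac12e^{-12\ee n}\|G_n\|$. As $\ee$ is arbitrarily small, \eqref{Gap} and \eqref{Reg} follow by compactness.

If $\gamma\in\Gamma_z$ is proximal, the attracting line of $\gamma^*$ lies in $X$, because $X$ is closed, invariant and spans $V^*$. Therefore $(\gamma^*)^{\otimes k}$ is proximal on $V_k$. The proof of \eqref{Reg} thus applies to the matrices $(g_n^*)^{\otimes k}$ acting on $V_k$; reversing the order of the factors does not change the law of their product. Now $Q(G_n^*w)$ is the coefficient of this product given by $Q$ and $w^{\otimes k}$, and the norm of the product is at least $\|G_n^*w\|^k$. This proves \eqref{RegQ}.
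\end{proof}

\subsection{Behaviour on small discs}

\begin{lemma}\label{Lem-Stable}
There are $c,C>0$ such that, for all $z_*\in\D_2$, $r\in(0,1)$, $n\geq1$ and $f\in V^*\setminus\{0\}$,
\[
\PP\Big(\sup_{z\in B(z_*,r)}d\big(G_n(z)^*f,G_n(z_*)^*f\big)>r^{1/2}\Big)\leq Cnr^c.
\]
\end{lemma}

\begin{proof}
We may assume that $r$ is small. Let $m=\lfloor a\log(1/r)\rfloor$, where $0<a\leq1/\theta$ is a small constant. Write $G_n^*=h_q\cdots h_1$, where $h_1$ is a product of at most $m$ consecutive factors $g_j^*$ and the other blocks have exactly $m$ factors. Let $w_i$ be the normalized vector $h_i(z_*)\cdots h_1(z_*)f$.

If $a$ is small enough, the product of the $N_j$ over a given block is at most $r^{-1/8}$ with probability at least $1-r^c$. Cauchy's estimate then gives
\begin{align}\label{Block1}
d(h_i(z)w,h_i(z_*)w)\leq Cr^{3/4}\qquad\text{for all }z\in B(z_*,r),\ w\neq0.
\end{align}
For $i\geq2$, the matrix $h=h_i(z_*)$ is independent of $w_{i-1}$. By \eqref{Gap} and \eqref{Reg}, with probability at least $1-Cr^c$ we have $\|\wedge^2h\|\leq e^{-\theta m}\|h\|^2$ and $\|hw_{i-1}\|\geq e^{-\theta m/4}\|h\|$. Since $e^{-\theta m/4}\geq r^{1/4}$, every unit $w$ with $d(w,w_{i-1})\leq r^{1/2}$ then satisfies $\|hw\|\geq\frac12e^{-\theta m/4}\|h\|$. Therefore
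\begin{align}\label{Block2}
d(hw,hw_{i-1})\leq2e^{-\theta m/2}r^{1/2}\leq\tfrac12r^{1/2}.
\end{align}
If \eqref{Block1} and \eqref{Block2} hold for all blocks, induction on $i$ shows that $h_i(z)\cdots h_1(z)f$ is within angular distance $r^{1/2}$ of $w_i$ for all $z\in B(z_*,r)$.
\end{proof}

The next consequence plays the role of the Wegner estimate.

\begin{lemma}\label{Lem-Wegner}
For every $\ee>0$ there are $c,C>0$ such that, for all $z_*\in\D_2$, $n\geq1$ and unit $v,f$, the function $\langle f,G_n(\cdot)v\rangle$ vanishes somewhere in $B(z_*,e^{-\ee n})$ with probability at most $Ce^{-cn}$.
\end{lemma}

\begin{proof}
If it vanishes at $z$, then $\delta(G_n(z_*)^*f,v)\leq d(G_n(z)^*f,G_n(z_*)^*f)$. Outside an event of probability at most $Ce^{-cn}$, the left side is at least $e^{-\ee n/4}$ by \eqref{Reg}, and the right side is at most $e^{-\ee n/2}$ by Lemma \ref{Lem-Stable}.
\end{proof}

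We also need a standard fact from function theory. For a holomorphic function $P$ on $\D_4$, put
\[
L(P)=1+\sup_{\D_4}\log^+|P|+\log^-|P(0)|.
\]

\begin{lemma}\label{Lem-Jensen}
Suppose that $L=L(P)<\infty$. Then $P$ has at most $CL$ zeros in $\D_3$, and $\int_{\D_2}|\log|P||^4\leq CL^4$. If $S$ consists of these zeros and the origin, then $|P'(z)/P(z)|\leq CL/\dist(z,S)$ for $z\in\D_2\setminus S$.
\end{lemma}

\begin{proof}
The first claim is Jensen's formula. Let $z_j$ be the zeros in $\D_3$, and put $h=\log|P|-\sum_j\log|z-z_j|$. This function is harmonic on $\D_3$. It satisfies $h(0)\geq-CL$, and $h\leq CL$ by the maximum principle in $\D_4$. Harnack's inequality gives $|h|+|\nabla h|\leq CL$ on $\D_2$, and the other two claims follow.
\end{proof}

From now on, $(f_b)_{b\geq1}$ are independent covectors, uniformly distributed on the unit sphere of $V^*$ and independent of $(g_n)$. They satisfy
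\begin{align}\label{Uniform}
\PP\big(|\langle f_b,u\rangle|\leq s\|u\|\big)\leq Cs^2\qquad(u\neq0,\ s>0).
\end{align}
For $0\leq a<b$, we put $P_{a,b}(z)=\langle f_b,G_{a,b}(z)v\rangle$, and we denote by $Z_{a,b}$ the counting measure of the zeros of $P_{a,b}$. By \eqref{Decomp} and \eqref{Uniform},
\begin{align}\label{MomentL}
\E L(P_{a,b})^4\leq C(b-a)^4.
\end{align}
For the fixed covector $f$, we use \eqref{Reg} at $z=0$ and $\|G_n\|\geq1$ to get instead
\begin{align}\label{TailL}
\PP\big(L(P_n)>Cn\big)\leq Ce^{-cn}.
\end{align}

\section{Proof of the separation of the zeros}

\subsection{Hyperplanes almost tangent to a polynomial curve}

Fix $k\geq1$. Let $\mathcal P_k$ be the compact set of polynomials $p:\C\to V$ of degree at most $k$ such that $\frac13\leq\|p(s)\|\leq3$ for $|s|\leq1$. For $p\in\mathcal P_k$ and $\xi\geq0$, put
\[
T(p,\xi)=\Big\{w\in X:\ \|w\|=1,\ \min_{|s|\leq1}\big(|\langle w,p(s)\rangle|+|\langle w,p'(s)\rangle|\big)\leq\xi\Big\}.
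\]

\begin{lemma}\label{Lem-Tangent}
There are $\alpha,C>0$, depending on $k$, with the following property. For every $p\in\mathcal P_k$ and $\xi\in(0,1)$, there is a unit vector $Q\in\cR_{2k}$ such that $|Q|\leq C\xi^\alpha$ on $T(p,\xi)$.
\end{lemma}

\begin{proof}
We first show that, for each $p\in\mathcal P_k$, some unit vector $Q_p\in\cR_{2k}$ vanishes on $T(p,0)$. Since $\cR$ is a domain, it suffices to find a non-zero homogeneous element of degree at most $2k$ which vanishes there. Divide $p$ by the greatest common divisor of its coordinates, and call the quotient $\tilde p$. The divisor has no zero in the closed unit disc. Hence $\langle w,\tilde p(\cdot)\rangle$ and its derivative have a common zero whenever $w\in T(p,0)$. If $\tilde p$ is constant, the linear form $w\mapsto\langle w,\tilde p\rangle$ is the required element.

Suppose that $\tilde p$ has degree $m\geq1$, and regard $q(s)=\langle w,\tilde p(s)\rangle$ as an element of $\cR[s]$. Its degree in $s$ is $m$, because $X$ spans $V^*$. The resultant of $q$ and $q'$ belongs to $\cR_{2m-1}$ and vanishes on $T(p,0)$. Assume that it is zero in $\cR$. Then $q$ has a repeated factor over the field of fractions of $\cR$. By Lemma \ref{Lem-UFD} and Gauss's lemma, $q=q_1^2q_2$ with $q_1,q_2\in\cR[s]$ and $\deg_sq_1\geq1$. For the grading of $\cR[s]$ induced by that of $\cR$, the element $q$ is homogeneous of degree one. Its factors are homogeneous, so $q_1$ has degree zero, that is, $q_1\in\C[s]$. A root of $q_1$ is then a common root of the coordinates of $\tilde p$, which is impossible. Thus the resultant is the required element.

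Now define, with the convention $\sup\emptyset=0$,
\[
\Phi(\xi)=\sup_{p\in\mathcal P_k}\ \inf_{Q\in\cR_{2k},\,\|Q\|=1}\ \sup_{w\in T(p,\xi)}|Q(w)|.
\]
We claim that $\Phi(\xi)\to0$ as $\xi\to0$. Otherwise, by compactness, there are $\xi_i\to0$, $p_i\to p$ and $w_i\in T(p_i,\xi_i)$ with $w_i\to w$ and $|Q_p(w_i)|\geq c$. But $w\in T(p,0)$, so $Q_p(w)=0$, a contradiction. By the Tarski--Seidenberg theorem, $\Phi$ is a semi-algebraic function. A bounded semi-algebraic function on $(0,1)$ which tends to $0$ at $0$ is $O(\xi^\alpha)$ for some $\alpha>0$; see \cite[Chapter 2]{BCR98} for both facts.
\end{proof}

\subsection{Proof of Theorem \ref{Thm-Sep}}

Let $n$ be large and put $\rho=e^{-\ee n/5}$. Call $z\in\D_1$ \emph{bad} if it is a zero of $P_{0,n}$ and there is a second zero in $B(z,\rho^5)$. We have to show that bad points exist with probability at most $Ce^{-cn}$. For $0\leq j\leq n$, write
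\[
P_{0,n}=\langle w_j,u_j\rangle,\qquad u_j(z)=G_{0,j}(z)v,\qquad w_j(z)=G_{j,n}(z)^*f_n.
\]

\medskip
\textit{The scale of variation of $u_j$.} For $z\in\D_1$, let $t_j(z)$ be the largest $t\leq1$ such that
\[
\|u_j(z')-u_j(z)\|\leq\tfrac13\|u_j(z)\|\qquad\text{for all }z'\in B(z,t).
\]
Then $t_0(z)=1$. For $|z'-z|\leq t_{j-1}(z)$, the Schwarz lemma for $u_{j-1}$ and Cauchy's estimate for $g_j$ give
\[
\|u_j(z')-u_j(z)\|\leq N_j\|u_{j-1}(z)\|\frac{|z'-z|}{t_{j-1}(z)}\leq N_j^2\|u_j(z)\|\frac{|z'-z|}{t_{j-1}(z)}.
\]
Consequently,
\begin{align}\label{ScaleStep}
t_j(z)\geq t_{j-1}(z)/(3N_j^2).
\end{align}
By Markov's inequality, we can choose $C_0$ large and $a>0$ small so that, with probability at least $1-Ce^{-cn}$,
\begin{align}\label{GoodN}
\prod_{i\leq n}N_i\leq e^{C_0n}\qquad\text{and}\qquad\prod_{i\in J}3N_i^2\leq\rho^{-1}
\end{align}
for every interval $J\subset\{1,\dots,n\}$ with at most $an+1$ elements.

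Suppose that \eqref{GoodN} holds and that $t_n(z)<\rho^2$. Let $j$ be the first time with $t_j(z)<\rho$. By \eqref{ScaleStep} and \eqref{GoodN}, we have $t_j(z)\geq\rho^2$ and $n-j>an$. Thus, on the event \eqref{GoodN}, every $z\in\D_1$ either satisfies $t_n(z)\geq\rho^2$ or belongs to one of the sets
\[
E_j=\{z\in\D_1:\ \rho^2\leq t_j(z)<\rho\},\qquad1\leq j\leq(1-a)n.
\]

\medskip
\textit{Bad points with $t_n(z)\geq\rho^2$.} For such a point, $|P_{0,n}|\leq2\|u_n(z)\|$ on $B(z,\rho^2)$. Let $\zeta$ be a point of the lattice $\rho^5(\Z+i\Z)$ nearest to $z$. Dividing $P_{0,n}$ by the linear factors of the two zeros and using the maximum principle, we get
\[
|\langle f_n,u_n(\zeta)\rangle|\leq C(\rho^5/\rho^2)^2\|u_n(z)\|\leq C\rho^6\|u_n(\zeta)\|.
\]
By \eqref{Uniform}, this has probability at most $C\rho^{12}$ for each $\zeta$. There are at most $C\rho^{-10}$ lattice points in $\D_2$. Hence such bad points exist with probability at most $C\rho^2$.

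\medskip
\textit{A covering of $E_j$.} Fix $j\leq(1-a)n$. We condition on $g_1,\dots,g_j$ and assume that $\prod_{i\leq j}N_i\leq e^{C_0n}$. The set $E_j$ is now deterministic, and
\begin{align}\label{Range}
e^{-C_0n}\leq\|u_j\|\leq e^{C_0n}\qquad\text{on }\D_4.
\end{align}
It remains to show that $E_j$ contains a bad point with conditional probability at most $Ce^{-cn}$.

Choose an orthonormal basis of $V$ in which all coordinates of $u_j(0)$ are equal, and apply Lemma \ref{Lem-Jensen} to each coordinate of $u_j$. We obtain a set $S\ni0$ of at most $Cn$ points such that $\|u_j'(z)\|\leq Cn\|u_j(z)\|/\dist(z,S)$ on $\D_2$. Gronwall's inequality yields
\begin{align}\label{ScaleDist}
t_j(z)\geq c\,\dist(z,S)/n\qquad(z\in\D_1).
\end{align}
To each $z\in E_j$ we attach a disc $B(\zeta,t)$ as follows. The radius $t$ is the power of $2$ in $(t_j(z)/4,t_j(z)/2]$, and $\zeta$ is a point of $\frac t2(\Z+i\Z)$ nearest to $z$. Then $z\in B(\zeta,t/2)$ and $B(\zeta,t)\subset B(z,t_j(z))$, so that
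\begin{align}\label{Flat}
\rho^2/4\leq t\leq\rho\qquad\text{and}\qquad\tfrac12\|u_j(\zeta)\|\leq\|u_j\|\leq2\|u_j(\zeta)\|\quad\text{on }B(\zeta,t).
\end{align}
There are at most $Cn$ possible radii. By \eqref{ScaleDist} we have $\dist(\zeta,S)\leq Cnt$, so for each radius there are at most $Cn^3$ possible centres. Altogether at most $Cn^4$ discs occur. It therefore suffices to fix one of them and to show that $B(\zeta,t/2)$ contains a bad point with conditional probability at most $Ce^{-cn}$.

\medskip
\textit{Estimate for one disc.} Let $k=\lceil10C_0/\ee\rceil$. Put $u(s)=u_j(\zeta+ts)/\|u_j(\zeta)\|$, and let $p$ be the Taylor polynomial of degree $k$ of $u$ at $0$. By \eqref{Range} and Cauchy's estimates,
\begin{align}\label{Taylor}
\sup_{|s|\leq1}\|u(s)-p(s)\|\leq e^{2C_0n}\rho^{k+1}\leq\rho.
\end{align}
In view of \eqref{Flat}, $p\in\mathcal P_k$.

Fix a unit vector $w_*\in X$. Put $h=G_{j,n}(\zeta)^*$ and $w=hw_*/\|hw_*\|\in X$. The pair $(G_{j,n},f_n)$ is independent of the conditioning, and $n-j\geq an$. By \eqref{Gap} and \eqref{Reg}, outside an event of probability at most $Ce^{-cn}$,
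\[
d(w_j(\zeta),w)\leq\frac{\|\wedge^2h\|}{\|hf_n\|\,\|hw_*\|}\leq e^{-\theta an/2}.
\]
Combining this with Lemma \ref{Lem-Stable} for $r=\rho$, we see that, with probability at least $1-Ce^{-cn}$,
\begin{align}\label{Frozen}
d(w_j(z),w)\leq\xi:=\rho^{1/2}+e^{-\theta an/2}\qquad\text{for all }z\in B(\zeta,t).
\end{align}

Assume \eqref{Frozen}, and choose a unit vector $e\in V$ with $\langle w,e\rangle=1$. The covector $\tilde w(z)=w_j(z)/\langle w_j(z),e\rangle$ is holomorphic on $B(\zeta,t)$ and satisfies $\|\tilde w(z)-w\|\leq2\xi$. The function $\Psi(s)=\langle\tilde w(\zeta+ts),u(s)\rangle$ has the same zeros in the unit disc as $P_{0,n}(\zeta+ts)$. By \eqref{Taylor},
\[
\sup_{|s|\leq1}|\Psi(s)-\langle w,p(s)\rangle|\leq C\xi.
\]
Suppose that $\zeta+ts_0$ is bad, with $|s_0|\leq1/2$. Then $\Psi$ vanishes at $s_0$ and has a second zero within $4\rho^3$ of $s_0$. Since $|\Psi|\leq C$, this implies $|\Psi'(s_0)|\leq C\rho^3$. By Cauchy's estimate,
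\[
|\langle w,p(s_0)\rangle|+|\langle w,p'(s_0)\rangle|\leq C\xi,
\]
that is, $w\in T(p,C\xi)$. Lemma \ref{Lem-Tangent} provides a unit vector $Q\in\cR_{2k}$, depending only on $p$ and $\xi$, such that $|Q|\leq e^{-c_1n}$ on $T(p,C\xi)$. Here $c_1>0$ is independent of $n$, of $j$ and of the disc. Finally, \eqref{RegQ}, applied to $G_{j,n}(\zeta)$ with $c_1/2$ in place of $\ee$, gives
\[
\PP\big(|Q(w)|\leq e^{-c_1n}\big)\leq Ce^{-c(n-j)}\leq Ce^{-can}.
\]
This completes the proof. \qed

\section{Proof of the Poisson limit theorem}\label{Sec-Poisson}

\subsection{Approximate additivity of the zeros}

For $\varphi\in C_c^2(\D_1)$ we have $Z_{a,b}(\varphi)=\frac1{2\pi}\int\Delta\varphi\,\log|P_{a,b}|$. We write $\|\cdot\|_2$ for the norm of $L^2(\PP)$.

\begin{lemma}\label{Lem-Local}
Let $0\leq n_1\leq n_2<n_3\leq n_4$ and $\varphi\in C_c^2(\D_1)$. Put $\ell=n_3-n_2$ and
\[
R=Z_{n_1,n_4}(\varphi)-Z_{n_1,n_3}(\varphi)-Z_{n_2,n_4}(\varphi)+Z_{n_2,n_3}(\varphi).
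\]
Then $\|R\|_2\leq C(n_4-n_1)e^{-c\ell}\|\Delta\varphi\|_\infty$. If $f_{n_4}$ is replaced by the fixed covector $f$ in the first and third terms, the same bound holds for $R\mathbf 1_\Omega$, where $\Omega$ is an event of probability at least $1-Ce^{-c\ell}$.
\end{lemma}

\begin{proof}
We have $R=\frac1{2\pi}\int\Delta\varphi\,\log|\Theta|$, where
\[
\Theta(z)=\frac{P_{n_1,n_4}(z)P_{n_2,n_3}(z)}{P_{n_1,n_3}(z)P_{n_2,n_4}(z)}
=\frac{\langle f',hv'\rangle\langle f_{n_3},hv\rangle}{\langle f_{n_3},hv'\rangle\langle f',hv\rangle}.
\]
Here $h=G_{n_2,n_3}(z)$, and $v'$ and $f'$ are the normalized vectors $G_{n_1,n_2}(z)v$ and $G_{n_3,n_4}(z)^*f_{n_4}$. The matrix $h$ is independent of $(v',f',f_{n_3})$. We use \eqref{Binet}, \eqref{Gap}, and \eqref{Reg} with $\ee=\theta/4$. They show that, for each $z$, we have $|\Theta(z)-1|\leq e^{-\theta\ell/2}$ outside an event of probability at most $Ce^{-c\ell}$. The Cauchy--Schwarz inequality on the product of $\D_1$ and the probability space then gives
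\[
\E\int_{\D_1}|\log|\Theta||^2\leq Ce^{-\theta\ell}+Ce^{-c\ell/2}\Big(\E\int_{\D_1}|\log|\Theta||^4\Big)^{1/2}.
\]
By Lemma \ref{Lem-Jensen} and \eqref{MomentL}, the last expectation is at most $C(n_4-n_1)^4$. This proves the first assertion. For the second, let $\Omega$ be the event that both functions involving $f$ satisfy $L\leq C(n_4-n_1)$. Its probability is estimated by \eqref{TailL}, and the same computation applies on $\Omega$.
\end{proof}

Put $e_m(\varphi)=\E Z_{0,m}(\varphi)$.

\begin{lemma}\label{Lem-Mean}
For $\varphi\in C_c^2(\D_1)$ and $m\geq\ell\geq1$,
\begin{align}\label{Mean}
|e_m(\varphi)-e_\ell(\varphi)-(m-\ell)\cN(\varphi)|\leq Ce^{-c\ell}\|\Delta\varphi\|_\infty.
\end{align}
Moreover, $\cN(B(z,r))\leq Cr^c$ whenever $B(z,2r)\subset\D_1$.
\end{lemma}

\begin{proof}
By \eqref{Decomp}, \eqref{Uniform} and Lemma \ref{Lem-Known}, the functions $\frac1m\E\log|P_{0,m}|$ converge boundedly to $\lambda_1$ on $\D_1$. Hence $e_m(\varphi)/m\to\cN(\varphi)$. Lemma \ref{Lem-Local} with the times $(0,1,m,m+1)$ gives, for $m\geq2$,
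\[
|e_{m+1}(\varphi)-2e_m(\varphi)+e_{m-1}(\varphi)|\leq Ce^{-cm}\|\Delta\varphi\|_\infty.
\]
Thus $e_{m+1}(\varphi)-e_m(\varphi)$ converges exponentially fast, and its limit must be $\cN(\varphi)$. Summation gives \eqref{Mean}.

For the last claim, let $r$ be small and take $\mathbf 1_{B(z,r)}\leq\varphi\leq\mathbf 1_{B(z,2r)}$ with $\|\Delta\varphi\|_\infty\leq Cr^{-2}$. Let $\ell=\lceil(3/c)\log(1/r)\rceil$, with $c$ as in \eqref{Mean}. Then $\cN(\varphi)\leq e_{\ell+1}(\varphi)+Cr$. Lemmas \ref{Lem-Wegner} and \ref{Lem-Jensen}, \eqref{MomentL} and the Cauchy--Schwarz inequality bound $e_{\ell+1}(\varphi)$ by $Cr^{c'}$ for some $c'>0$.
\end{proof}

\subsection{Poisson approximation on small sets}

\begin{proposition}\label{Prop-Poisson}
For every integer $\beta\geq1$ there is a finite measure $\Pi_\beta$ on $\D_1$ with the following property. Let $K_n\subset\D_1$ be compact sets such that, for large $n$,
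\[
\diam K_n\leq n^{-1/3}\qquad\text{and}\qquad\cN(K_n)+\Pi_\beta(K_n)\leq C/n.
\]
Let $\varphi_n\geq0$ be $C^2$ functions supported in $K_n$, with $\|\varphi_n\|_{C^2}=O(n^\beta)$. Then \eqref{Poisson} holds.
\end{proposition}

\begin{proof}
Let $\ell=\lceil A\log n\rceil$. We choose $A=A(\beta)$ so that $n^{2\beta}e^{-c\ell}\leq n^{-10}$ for the constants $c$ of Lemma \ref{Lem-Local} and of \eqref{Mean}. Put $\ee=1/(12A)$, so that $n^{-1/3}\leq e^{-3\ee\ell}$ for large $n$. Denoting by $z_i^{(m)}$ the zeros of $P_{0,m}$ in $\D_1$, define
\[
\Pi_\beta=\sum_{m\geq1}\E\sum_{i\neq j}\mathbf 1_{\{|z_i^{(m)}-z_j^{(m)}|\leq e^{-\ee m}\}}\,\delta_{z_i^{(m)}}.
\]
By Theorem \ref{Thm-Sep}, Lemma \ref{Lem-Jensen}, \eqref{MomentL} and the Cauchy--Schwarz inequality, the $m$-th term has mass at most $Cm^2e^{-cm}$. Hence $\Pi_\beta$ is finite.

Put $\psi=1-e^{-\varphi_n}$ and $b_n=n\cN(\psi)$. Then $0\leq\psi\leq\mathbf 1_{K_n}$, the sequence $(b_n)$ is bounded, and the Laplacians of $\varphi_n$, $\psi$ and $\psi^2$ are $O(n^{2\beta})$. Fix an integer $M\geq1$ and let $m=\ell\lfloor n/(M\ell)\rfloor$. Call a time interval \emph{short} if its length lies between $\ell$ and $(M+1)\ell$. By Lemma \ref{Lem-Wegner}, the coefficient over a short interval, with a random or a fixed covector, has a zero in $K_n$ with probability $O(n^{-c})$. Here $c$ may depend on $M$.

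\medskip
\textit{Reduction to independent blocks.} Apply Lemma \ref{Lem-Local} with the fixed covector $f$ and the times $(0,Mm-\ell,Mm,n)$. The last two terms of $R$ correspond to short intervals, so $Z_n(\varphi_n)-Z_{0,Mm}(\varphi_n)\to0$ in probability. Next, let $\ell\leq a$ and $a+\ell\leq b\leq n$. Using Lemma \ref{Lem-Local} with the times $(0,a-\ell,a,b)$ and $(a-\ell,a,a+\ell,b)$, we obtain
\[
(Z_{0,b}-Z_{0,a}-Z_{a,b})(\varphi_n)=(Z_{a-\ell,a+\ell}-Z_{a-\ell,a}-Z_{a,a+\ell})(\varphi_n)+o(1)
\]
in $L^2(\PP)$. The three intervals on the right are short. We use this with $(a,b)=(im,(i+1)m)$ for $1\leq i<M$. Since the measures $Z_{im,(i+1)m}$ are i.i.d., it follows that
\begin{align}\label{Blocks}
\E e^{-Z_n(\varphi_n)}=\big(\E e^{-Z_{0,m}(\varphi_n)}\big)^M+o(1).
\end{align}

\medskip
\textit{The first moment.} By the Cauchy--Schwarz inequality, $e_\ell(\psi)\leq C\ell n^{-c}\to0$. Hence \eqref{Mean} gives
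\begin{align}\label{First}
e_m(\psi)=b_n/M+o(1).
\end{align}

\medskip
\textit{The second factorial moment.} For $2\leq k\leq n/\ell$, put
\begin{align*}
q_k&=\E\big[Z_{0,k\ell}(\psi)^2-Z_{0,k\ell}(\psi^2)\big]
=\E\sum_{i\neq j}\psi(z_i^{(k\ell)})\psi(z_j^{(k\ell)})\geq0,\\
\kappa_k&=\Var Z_{0,k\ell}(\psi)-e_{k\ell}(\psi^2)=q_k-e_{k\ell}(\psi)^2.
\end{align*}
Since $\diam K_n\leq e^{-3\ee\ell}$, the definition of $\Pi_\beta$ shows that
\begin{align}\label{q23}
q_2+q_3\leq\Pi_\beta(K_n)\leq C/n.
\end{align}
To pass to large $k$, we show that $\kappa_k$ is almost affine in $k$. Let
\[
Y_0=Z_{0,\ell}(\psi),\qquad Y_i=Z_{(i-1)\ell,(i+1)\ell}(\psi)-Z_{(i-1)\ell,i\ell}(\psi)\quad(i\geq1).
\]
Apply Lemma \ref{Lem-Local} with the times $(0,(i-1)\ell,i\ell,(i+1)\ell)$, and sum over $i$. This gives
\[
\|Z_{0,k\ell}(\psi)-(Y_0+\dots+Y_{k-1})\|_2\leq Cn^{-8}.
\]
As $\|Z_{0,k\ell}(\psi)\|_2\leq Cn$, the variances of these two variables differ by $O(n^{-7})$. The sequence $(Y_i)_{i\geq1}$ is stationary, and $Y_i,Y_{i'}$ are independent whenever $i,i'\geq0$ and $|i-i'|\geq2$. So $\Var(Y_0+\dots+Y_{k-1})$ is an affine function of $k\geq2$. By \eqref{Mean}, $e_{k\ell}(\psi^2)$ is affine in $k$ up to $O(n^{-10})$. Therefore
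\[
\kappa_k=\kappa_2+(k-2)(\kappa_3-\kappa_2)+O(n^{-6}).
\]
Again by \eqref{Mean}, $e_{3\ell}(\psi)\geq e_{2\ell}(\psi)-Cn^{-10}$. Hence $\kappa_3-\kappa_2\leq q_3+Cn^{-9}$, and clearly $\kappa_2\leq q_2$. Taking $k=m/\ell$ and using \eqref{q23}, we find $\kappa_k\leq C/\ell$. Together with \eqref{First}, this yields
\begin{align}\label{Second}
q_{m/\ell}\leq(b_n/M)^2+o(1).
\end{align}

\medskip
\textit{Conclusion.} We have $e^{-Z_{0,m}(\varphi_n)}=\prod_i(1-\psi(z_i^{(m)}))$. By Bonferroni's inequalities,
\[
0\leq\E e^{-Z_{0,m}(\varphi_n)}-1+e_m(\psi)\leq q_{m/\ell}.
\]
From \eqref{First} and \eqref{Second} we get $|\E e^{-Z_{0,m}(\varphi_n)}-e^{-b_n/M}|\leq C/M^2+o(1)$, with $C$ independent of $M$. Then \eqref{Blocks} gives
\[
\limsup_{n\to\infty}\big|\E e^{-Z_n(\varphi_n)}-e^{-b_n}\big|\leq C/M.
\]
Letting $M\to\infty$ proves \eqref{Poisson}.
\end{proof}

\subsection{Proof of Theorem \ref{Thm-Poisson}}

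For each $z\in\D_1$, the Furstenberg--Kesten theorem and \eqref{Reg} show that $\frac1n\log|P_n(z)|\to\lambda_1(z)$ in probability. By \eqref{TailL} and Lemma \ref{Lem-Jensen}, these functions are bounded in $L^4(\D_1)$ with probability tending to one. Hence they converge in $L^1(\D_1)$ in probability. Taking Laplacians gives $Z_n/n\to\cN$.

By the differentiation theorem for Radon measures \cite[Theorem 2.12]{Mat95}, $\cN$-almost every $z_0\in\D_1$ satisfies
\[
\limsup_{r\to0}\frac{\Pi_\beta(B(z_0,r))+\pi r^2}{\cN(B(z_0,r))}<\infty\qquad\text{for every integer }\beta\geq1.
\]
At such a point, the assumption $\cN(B(z_0,r_n))=O(1/n)$ implies $r_n=O(n^{-1/2})$ and $\Pi_\beta(B(z_0,r_n))=O(1/n)$. Proposition \ref{Prop-Poisson} with $K_n=B(z_0,r_n)$ gives \eqref{Poisson}.

For the last assertion, note that an $\cN$-null set meets $\{\varrho>0\}$ in a Lebesgue null set. For Lebesgue almost every $z_0$, the image of $n\cN$ under $z\mapsto\sqrt n(z-z_0)$ converges vaguely to $\varrho(z_0)$ times Lebesgue measure. Apply \eqref{Poisson} to $\varphi_n(z)=\varphi(\sqrt n(z-z_0))$, where $0\leq\varphi\in C_c^2(\C)$. The Laplace functionals converge to that of the stated Poisson process, and this implies convergence in distribution. \qed

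\section{Proof of the results on band matrices}

\subsection{Transfer matrices}

For $W\times W$ matrices $S$, write
\[
\mathsf u(S)=\begin{pmatrix}I&S\\0&I\end{pmatrix},\qquad
\mathsf l(S)=\begin{pmatrix}I&0\\S&I\end{pmatrix},\qquad
\mathsf J=\begin{pmatrix}0&-I\\I&0\end{pmatrix}.
\]
The transfer matrices of $H_n$ are
\[
T_k(z)=\tau_k\,\diag(\sB_k^{-1},\sC_k)\,\mathsf u(\sA_k-z)\,\mathsf J.
\]
Here $\tau_k$ is the principal $2W$-th root of $\det\sB_k/\det\sC_k$, so that $\det T_k=1$. In cases (ii) and (iii) of \ref{A4}, we have $\tau_k=1$ and $T_k(z)\in\mathrm{Sp}_{2W}(\C)$.

Let $\mathbf G_0=\mathrm{SL}_{2W}(\C)$ in case (i), and $\mathbf G_0=\mathrm{Sp}_{2W}(\C)$ in the other two cases. Let $v$ be the exterior product of the first $W$ basis vectors of $\C^{2W}$, and let $V\subset\wedge^W\C^{2W}$ be the span of its $\mathbf G_0$-orbit. Let $f\in V^*$ be the coordinate along $v$. Denote by $\mathbf G$ and $g_k(z)$ the images of $\mathbf G_0$ and $T_k(z)$ in $\mathrm{SL}(V)$.

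\begin{lemma}\label{Lem-Transfer}
Under \ref{A4}, conditions \ref{A1}--\ref{A3} hold with $U=\C$, and the zeros of $\langle f,G_n(z)v\rangle$ are the eigenvalues of $H_n$.
\end{lemma}

\begin{proof}
For large $|z|$, define $M_0=0$, $S_k=\sA_k-z-M_{k-1}$ and $M_k=\sC_kS_k^{-1}\sB_k$. The $S_k$ are the successive Schur complements of $H_n-z$, so $\det(H_n-z)=\prod_{k\leq n}\det S_k$. A direct computation gives
\[
T_k(z)\begin{pmatrix}I\\M_{k-1}\end{pmatrix}=\begin{pmatrix}I\\M_k\end{pmatrix}\tau_k\sB_k^{-1}S_k.
\]
Therefore $\langle f,G_n(z)v\rangle=\det(H_n-z)\prod_{k\leq n}(\tau_k^W/\det\sB_k)$ for large $|z|$, and hence for all $z$. Condition \ref{A3} holds by construction, and \ref{A1} follows from the moment assumption in \ref{A4}. It remains to check \ref{A2} at a fixed $z$.

\medskip
\textit{Zariski density.} The Zariski closure $\mathbf H$ of the semigroup generated by the support of $T_1(z)$ is a group. Take two points $T,T'$ of this support with the same $(\sB,\sC)$ and with diagonal blocks $\sA,\sA'$. Then
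\begin{align}\label{Unipotent}
T^{-1}T'=\mathsf l(\sA-\sA'),\qquad T'T^{-1}=\mathsf u\big(\sB^{-1}(\sA'-\sA)\sC^{-1}\big).
\end{align}
A Zariski closed subgroup of a complex vector space is a linear subspace. Thus $\mathbf H$ contains $\mathsf l(\mathcal L)$ and $\mathsf u(\sB^{-1}\mathcal L\sC^{-1})$. In cases (i) and (ii), these two groups generate $\mathbf G_0$.

In case (iii) we argue as in Goldsheid \cite{Gol95}. The space $\mathcal L$ consists of the diagonal matrices, so $\mathbf H$ contains $\mathrm{SL}_2(\C)^W$. In particular, it contains $\mathsf J$ and the diagonal torus. Consequently, the linear space $\{S:\mathsf u(S)\in\mathbf H\}$ contains the adjacency matrix and is invariant under $S\mapsto DSD$ for invertible diagonal $D$. Hence it contains $E_{ij}+E_{ji}$ for each edge $\{i,j\}$, where $E_{ij}$ are the matrix units. In the Lie algebra of $\mathbf H$, the bracket of the generators of $\mathsf u(E_{ij}+E_{ji})$ and $\mathsf l(E_{jj})$ is $\diag(E_{ij},-E_{ji})$. Since the graph is connected, these elements and the torus generate all matrices $\diag(g,(g^T)^{-1})$, $g\in\mathrm{GL}_W(\C)$. Conjugating by them, we obtain $\mathsf u(S),\mathsf l(S)\in\mathbf H$ for all symmetric $S$. Thus $\mathbf H=\mathbf G_0$.

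\medskip
\textit{Proximality.} In all three cases $\mathcal L$ contains an invertible matrix. The additive group generated by the differences $\sA-\sA'$ is Zariski dense in $\mathcal L$, so it also contains an invertible matrix $D$. By \eqref{Unipotent}, the group generated by $\Gamma_z$ contains $\wedge^W\mathsf l(jD)$ for all $j\in\Z$. As $j\to\infty$, the operators $j^{-W}\wedge^W\mathsf l(jD)$ converge on $V$ to an operator of rank one.

We now use a theorem of Goldsheid and Margulis \cite{GM89}; see also \cite[Chapter 6]{BQ16}. For an irreducible semigroup $\Gamma$ of invertible real matrices, the least rank of a non-zero element of $\overline{\R\Gamma}$ does not change when $\Gamma$ is replaced by its real Zariski closure. This closure contains the group generated by $\Gamma$. If $\Gamma_z$ is irreducible on $V$ over $\R$, we apply the theorem to $V$. Otherwise, irreducibility over $\C$ implies that $V=V_0\oplus iV_0$ with $V_0$ a real irreducible invariant subspace, and we apply it to $V_0$. In both cases $\overline{\R\Gamma_z}$ contains an operator of complex rank one. For an irreducible semigroup this implies proximality \cite[Lemma 4.1]{BQ16}.
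\end{proof}

\subsection{Proof of Theorem \ref{Thm-Band}}

\textit{Proof of} (a). By Lemma \ref{Lem-Transfer}, Theorem \ref{Thm-Poisson} applies. The inequalities of Weyl and Hadamard give
\[
\E\sum_j\log^+|z_j|\leq\tfrac12\E\log\det(I+H_n^\dagger H_n)\leq\tfrac12\sum_i\E\log\big(1+(H_n^\dagger H_n)_{ii}\big)\leq Cn,
\]
where $H_n^\dagger$ is the conjugate transpose. Thus no mass of $Z_n/n$ escapes to infinity, and $\cN(\C)=W$.

\medskip
\textit{Proof of} (b). By (a), it suffices to show that $\lambda_1$ is smooth. We use the classical observation that changing $z$ amounts to translating the density of the diagonal entries; see \cite{ST85}. Let $\mu_z$ be the law of $g_1(z)$, and let $\mathcal B_\gamma$ be the space of $\gamma$-H\"older functions on the projective space of $V$. For $x=\C u$, put $\sigma(g,x)=\log(\|gu\|/\|u\|)$. The function $\sigma(g,\cdot)\in\mathcal B_\gamma$ and the operator $\phi\mapsto\phi(g\,\cdot)$ on $\mathcal B_\gamma$ both have norm at most $C_\gamma N(g)^{4\gamma}$. For small $\gamma$, this bound is integrable against all derivatives of the translated density. Therefore the function $\int\sigma(g,\cdot)\,\mu_z(dg)$ and the Markov operator $\phi\mapsto\int\phi(g\,\cdot)\,\mu_z(dg)$ are smooth in $z$ for the corresponding norms.

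For fixed $z$ and small $\gamma$, the eigenvalue $1$ of this operator is simple and isolated, by Le Page's theorem \cite{LeP82,BQ16}. Hence the stationary measure $\nu_z$, viewed in the dual of $\mathcal B_\gamma$, is smooth near that point. Furstenberg's formula $\lambda_1(z)=\iint\sigma(g,x)\,\mu_z(dg)\,\nu_z(dx)$ shows that $\lambda_1$ is smooth.

\medskip
\textit{Proof of} (c). By (a), $\cN$ is carried by $\R$. By Lemma \ref{Lem-Mean}, $F$ is locally H\"older continuous. After a real translation we may restrict attention to $x_0\in(-1,1)$. Let $\Pi'_\beta$ be the sum of Lebesgue measure on $(-1,1)$ and the projection of $\Pi_\beta$ to the real axis. On the line, the uncentred maximal inequality holds for every Radon measure. Hence $\cN$-almost every $x_0$ satisfies
\begin{align}\label{Maximal}
\sup_{I\ni x_0}\frac{\Pi'_\beta(I)}{\cN(I)}<\infty\qquad\text{for every integer }\beta\geq1,
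\end{align}
where $I$ runs over open intervals.

Fix such an $x_0$ and a Lipschitz function $\varphi\geq0$ supported in $[-R,R]$. Put
\[
\phi_n(x)=\varphi\big(n(F(x)-F(x_0))\big),\qquad I_n=\{x:\ n|F(x)-F(x_0)|<R+1\}.
\]
Then $\cN(I_n)\leq(2R+2)/n$. By \eqref{Maximal}, the length of $I_n$ and $\Pi'_\beta(I_n)$ are $O(1/n)$. Since $F$ is continuous, for large $n$ we have
\[
n\int(1-e^{-\phi_n})\,d\cN=\int_\R(1-e^{-\varphi(t)})\,dt.
\]
Let $\tilde\phi_n$ be a mollification of $\phi_n$ at scale $n^{-b}$. If $b$ is a large enough constant, the H\"older continuity of $F$ shows that $\tilde\phi_n$ is supported in $I_n$ and that $\|\tilde\phi_n-\phi_n\|_\infty=O(n^{-2})$. Put $\varphi_n(x+iy)=\tilde\phi_n(x)\chi(ny)$, where $0\leq\chi\in C_c^2(\R)$ and $\chi(0)=1$. Proposition \ref{Prop-Poisson} applies to $\varphi_n$, with $K_n$ equal to its support. The measures $Z_n$ and $n\cN$ are carried by $\R$ and have mass $nW$, so we may replace $\varphi_n$ by $\phi_n$ in \eqref{Poisson}. We conclude that
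\[
\E\exp\Big(-\sum_j\varphi\big(n(F(z_j)-F(x_0))\big)\Big)\longrightarrow\exp\Big(-\int_\R(1-e^{-\varphi(t)})\,dt\Big),
\]
which proves (c). \qed

\end{document}
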